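\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\one}{\vec{\mathbf 1}}

\begin{document}

\title[Sharp results for prescribed curvature problems]
{Sharp existence and regularity theorems for prescribed curvature
problems on complete noncompact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient condition for a noncompact manifold to
carry a complete conformal metric with a prescribed function of the negative
Schouten tensor, without assuming uniform ellipticity. The solution is
locally Lipschitz and smooth off a closed null set. We show that smoothness
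everywhere is guaranteed exactly in the uniformly elliptic case, and we find
the exact threshold on the cone for dropping the curvature hypothesis on a
compact set. As consequences, for $2\le k\le n$ the $\sigma_k$-Yamabe problem
in the negative cone can have no $C^2$ solution on a closed admissible
manifold, and for $k>n/2$ the $\sigma_k$-Loewner--Nirenberg problem can have
no viscosity solution.
\end{abstract}

\maketitle

\section{Introduction}

Every conformal class on a closed manifold contains a metric of constant
scalar curvature. On a noncompact manifold, where one also asks for
completeness, this is false \cite{Jin}, and existence results such as
\cite{AM} need curvature hypotheses. Yuan \cite[Theorem 1.5]{Y21} solved a
fully nonlinear version of the problem, given a complete admissible metric
with a suitable asymptotic property. His theorem has two restrictions. The
equation must be uniformly elliptic, which excludes the $\sigma_k$-curvature
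of the Schouten tensor for every $k\ge2$. Also, a curvature condition is
imposed on the whole manifold and not only near infinity. In this paper we
determine how far these restrictions can be removed.

All manifolds are connected and of dimension $n\ge3$. We write
\[
A_g=\frac1{n-2}\Big(Ric_g-\frac{R_g}{2(n-1)}g\Big)
\]
for the Schouten tensor, $\sigma_k$ for the $k$-th elementary symmetric
function, and $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. We begin with a
special case of our results.

\begin{theorem}\label{thm-special}
Let $2\le k\le n$, and let $(M,g)$ be complete and noncompact with
$\lambda(-g^{-1}A_g)\in\Gamma_k$ and
$\sigma_k(\lambda(-g^{-1}A_g))\ge\delta>0$. For every bounded smooth $\psi>0$
there is a complete conformal metric $\tilde g$ with
\[
\sigma_k(\lambda(-\tilde g^{-1}A_{\tilde g}))=\psi,\qquad
\lambda(-\tilde g^{-1}A_{\tilde g})\in\Gamma_k
\]
in the viscosity sense. It is locally Lipschitz, and smooth outside a closed
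set of measure zero. For all such $n$ and $k$ there are examples, with
$\psi\equiv1$, in which no complete $C^2$ solution exists.
\end{theorem}

The general problem is to find a complete metric $\tilde g=e^{2u}g$ with
\begin{equation}\label{main}
f(\lambda(-\tilde g^{-1}A_{\tilde g}))=\psi,\qquad 0<\psi\in C^\infty(M).
\end{equation}
As in \cite{CNS,Y21}, $\Gamma$ is an open symmetric convex cone with
$\Gamma_n\subseteq\Gamma\subseteq\Gamma_1$, and
$f\in C^\infty(\Gamma)\cap C(\bar\Gamma)$ satisfies
\begin{equation}\label{structure}
\begin{gathered}
f\text{ is symmetric, concave and homogeneous of degree one,}\\
f>0\text{ and }f_i:=\partial f/\partial\lambda_i>0\text{ in }\Gamma,\qquad
f|_{\partial\Gamma}=0,\qquad f(\one)=1,
\end{gathered}
\end{equation}
where $\one=(1,\dots,1)$. A metric is \emph{admissible} if
$\lambda(-\tilde g^{-1}A_{\tilde g})\in\Gamma$. We extend $f$ by zero outside
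$\Gamma$. Solutions and subsolutions are continuous viscosity ones, so $C^2$
solutions are automatically admissible.

Two properties of the cone will matter. It is of \emph{type 2} if
$(0,\dots,0,1)\in\Gamma$, and of \emph{type 1} otherwise \cite{CNS}. Type 2 is
equivalent to uniform ellipticity \cite{Y22}. Next, $\mu_\Gamma\in[0,n-1]$ is
defined by
\[
(-\mu_\Gamma,1,\dots,1)\in\partial\Gamma .
\]
For $k\ge2$ the cone $\Gamma_k$ is of type 1, and $\mu_{\Gamma_k}=(n-k)/k$.

The equations in \cite{Y21} are written for the modified Schouten tensors
\begin{equation}\label{modified}
f(\lambda(\tilde g^{-1}A^{\tau,\alpha}_{\tilde g}))=\psi,\qquad
A_g^{\tau,\alpha}=\frac{\alpha}{n-2}\Big(Ric_g-\frac{\tau R_g}{2(n-1)}g\Big),
\quad\alpha=\pm1 .
\end{equation}
In the range of $(\tau,\alpha)$ treated there, they are instances of
\eqref{main} with a cone of type 2 (see \S\ref{sec-cones}). Yuan later
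reached all cones of type 2 and allowed the eigenvalues to lie in $\bar\Gamma$
on a compact set \cite{Y22,Y23}. In \cite{Y25} he also removed the homogeneity
of $f$. For cones of type 1, Lipschitz solutions have been constructed on
Euclidean domains \cite{GLN}, on closed admissible manifolds \cite{LN}, and on
compact manifolds with boundary \cite{DN1,DN2}.

Consider the following two conditions.
\begin{enumerate}
\item[(A)] There is a complete continuous metric
$\underline g=e^{2\underline u}g$ which, outside a compact set $K_0$, is a
subsolution of \eqref{main} with $\psi$ replaced by $\Lambda_0\psi$, for some
$\Lambda_0>0$.
\item[(B)] For some $\Lambda_1>0$, equation \eqref{main} with $\psi$ replaced
by $\Lambda_1\psi$ has a subsolution on $M$, not necessarily complete.
\end{enumerate}
Under the hypotheses of \cite[Theorem 1.5]{Y21}, one metric satisfies both.
For cones of type 2, the weaker hypothesis of \cite{Y23} also implies both
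\cite[\S3.2]{Y23}.

\begin{theorem}\label{thm-main}
Let $M$ be noncompact and let $(f,\Gamma)$ satisfy \eqref{structure}. Then
\eqref{main} has a complete solution if and only if \textup{(A)} and
\textup{(B)} hold. In that case there is a complete solution $e^{2u}g$ such
that:
\begin{enumerate}
\item[(i)] $u\ge w$ for every subsolution $w$;
\item[(ii)] $u$ is locally Lipschitz, and it is smooth and admissible outside
a closed set of measure zero;
\item[(iii)] $u$ is smooth on $M$ if $\Gamma$ is of type 2.
\end{enumerate}
\end{theorem}

Partial regularity as in (ii) was proved by Wu \cite{Wu} for $\sigma_k$ when
$k=n$, or when $k>n/2$ and the metric is conformally flat. We reach every cone
by means of a Harnack inequality that holds at all small scales, with a
constant independent of $(f,\Gamma)$ (Theorem \ref{thm-grad}).

One would like a smooth solution whenever a smooth complete admissible
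subsolution is given, as in \cite{Y21}. This fails for every cone of type 1,
even when $\psi$ is constant.

\begin{theorem}\label{thm-nonsmooth}
Let $(f,\Gamma)$ satisfy \eqref{structure} with $\Gamma$ of type 1, and let
$\psi\equiv1/2$.
\begin{enumerate}
\item[(i)] There is a smooth complete admissible metric on $\R^n$, hyperbolic
outside a compact set, for which \eqref{main} has no complete $C^2$ solution.
\item[(ii)] There is a closed $n$-manifold with a smooth admissible metric for
which \eqref{main} has no $C^2$ solution.
\end{enumerate}
\end{theorem}

The known obstructions to smoothness
\cite{LN,LNX,Y23,FG} are topological. They concern manifolds with boundary or
with a singular set, and no smooth complete admissible metric is given there.
On closed manifolds, Gursky and Viaclovsky \cite{GV} found smooth solutions of
\eqref{modified} for $\sigma_k$ with $\alpha=-1$ and $\tau<1$. At $\tau=1$
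there are local counterexamples to the $C^2$ estimate \cite{STW}, but to our
knowledge no global one was known (see \cite{V}).

One would also like to assume only (A). The next theorem shows that the
threshold for this is $\mu_\Gamma=1$.

\begin{theorem}\label{thm-interior}
Let $(f,\Gamma)$ satisfy \eqref{structure}.
\begin{enumerate}
\item[(i)] Suppose that $\mu_\Gamma\ge1$ and that \textup{(A)} holds with
$\underline u\in C^2(M)$. Suppose that some $h\in C^2(M)$ is bounded above,
does not attain its supremum, and satisfies
\begin{equation}\label{nonpar}
\lambda(\underline g^{-1}\nabla^2_{\underline g}h)\in\bar\Gamma
\quad\text{outside a compact set.}
\end{equation}
Then \textup{(B)} holds, so \eqref{main} has a complete solution.
\item[(ii)] Suppose that $\mu_\Gamma<1$. There is a smooth metric on a closed
ball, Euclidean near the boundary, such that \eqref{main} has no subsolution
in the open ball for any $\psi$. This metric is conformal in the open ball to
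a complete metric that is hyperbolic outside a compact set.
\end{enumerate}
\end{theorem}

The condition on $h$ is a nonparabolicity condition at infinity. It cannot be
omitted (Remark \ref{rem-cusp}). It holds on the ends in the next corollary,
whose first part needs no curvature assumption on a compact set, in contrast
with \cite[Theorem 1.1]{Y21}.

\begin{corollary}\label{cor-ricci}
Let $(M,g)$ be complete and let $\psi>0$ be smooth and bounded.
\begin{enumerate}
\item[(i)] Suppose that, outside a compact set, $M$ is isometric to the
complement of a ball in a Cartan--Hadamard manifold with $Sec\le-\delta<0$.
Then for $1\le k\le n$ there is a smooth complete conformal metric with
$\lambda(-\tilde g^{-1}Ric_{\tilde g})\in\Gamma_k$ and
$\sigma_k(\lambda(-\tilde g^{-1}Ric_{\tilde g}))=\psi$.
\item[(ii)] Equation \eqref{main} has a complete solution for all such $\psi$
and all $(M,g)$ isometric, outside a compact set, to the complement of a ball
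in $\mathbb H^n$, if and only if $\mu_\Gamma\ge1$.
\end{enumerate}
\end{corollary}

Duncan and Nguyen \cite{DN1,DN2} solved the Loewner--Nirenberg problem for
\eqref{main} on all compact manifolds with boundary when $\mu_\Gamma\ge1$.
They also allow $\mu_\Gamma>1-\delta$, with $\delta$ depending on the
geometry. The general case is stated as open in \cite{DN2,FG}. Together with
their result, Theorem \ref{thm-interior}(ii) settles it.

\begin{corollary}\label{cor-LN}
The $\sigma_k$-Loewner--Nirenberg problem has a viscosity solution on every
compact Riemannian $n$-manifold with boundary if and only if $k\le n/2$.
\end{corollary}

For the family \eqref{modified}, the results read as follows.

\begin{corollary}\label{cor-tau}
Let $f$ be a multiple of $\sigma_k^{1/k}$, $2\le k\le n$. Theorem
\ref{thm-main} applies to \eqref{modified} in the closed range
\[
\alpha=-1,\ \tau\le1,\qquad\text{or}\qquad\alpha=1,\ \tau\ge1+k(n-2)/n .
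\]
The solution is smooth when the inequality is strict, and Theorem
\ref{thm-nonsmooth} applies at both endpoints. Part \textup{(i)} of Theorem
\ref{thm-interior} applies when $\alpha=-1$, $\tau\le2-2k/n$, or $\alpha=1$,
$\tau\ge2$. Part \textup{(ii)} applies in the rest of the range.
\end{corollary}

\begin{remark}
Corollary \ref{cor-LN} includes $n=3$. Remark 1.9 in the arXiv version of
\cite{DN2} regards that dimension as settled by \cite{Y24}. However, the
three-dimensional theorem of \cite{Y24} gives negative sectional curvature.
This corresponds to the cone $\{\lambda_i+\lambda_j>0,\ i\ne j\}$, for which
$\mu_\Gamma=1$, and does not cover smaller cones.
\end{remark}

\begin{remark}
We treat only homogeneous $f$. For cones of type 1, we do not decide whether
(B) follows when the metric in (A) has its eigenvalues in $\bar\Gamma$ on
$K_0$.
\end{remark}

Section \ref{sec-prelim} contains notation and the results that we quote. The
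Harnack inequality is proved in Section \ref{sec-local}. Theorems
\ref{thm-main}, \ref{thm-interior} and \ref{thm-nonsmooth} are proved in
Sections \ref{sec-exist}, \ref{sec-interior} and \ref{sec-nonsmooth}
respectively. Theorem \ref{thm-special} follows from Theorems \ref{thm-main}
and \ref{thm-nonsmooth} by rescaling.

\section{Preliminaries}\label{sec-prelim}

\subsection{Notation and conformal change}
For a symmetric $2$-tensor $X$ put $F(X)=f(\lambda(g^{-1}X))$. The function
$F$ is continuous, and
\begin{equation}\label{mono}
F(X+Y)\ge F(X)\quad\text{whenever }\lambda(g^{-1}Y)\in\bar\Gamma .
\end{equation}
With $S=-A_g$ we have
\[
W[u]:=-A_{e^{2u}g}=\nabla^2u-du\otimes du+\tfrac12|\nabla u|^2g+S,
\]
so \eqref{main} becomes
\begin{equation}\label{eq}
F(W[u])=\psi e^{2u}.
\end{equation}
This equation is unchanged when $(g,u)$ is replaced by $(e^{2P}g,u-P)$.

A continuous function $w$ is a subsolution if $F(W[\phi])\ge\psi e^{2w}$ at
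every local maximum of $w-\phi$ with $\phi\in C^2$. Supersolutions are defined
symmetrically. The maximum of two subsolutions is a subsolution. Subtracting a
constant from $w$ absorbs the factors $\Lambda_0$ and $\Lambda_1$ in (A) and
(B). The definition gives at once the following \emph{comparison principle}:
if $w$ is a subsolution and $u$ is a $C^2$ solution, then $w-u$ has no
positive local maximum.

For a Euclidean ball $B=B_r(y)$, the function
\[
u_B(x)=\log\frac{2r}{\big|r^2-|x-y|^2\big|}
\]
defines the hyperbolic metric both inside and outside $B$. It solves
\eqref{eq} with $\psi=1/2$. Outside $B$ we have $u_B\le-\log\dist(\cdot,B)$.

\subsection{Some facts on cones}\label{sec-cones}
The next lemma is known; see \cite[Section 4]{Y23}.

\begin{lemma}\label{lem-type1}
If $\Gamma$ is of type 1 and $\lambda(g^{-1}X)\in\Gamma$, then $X$ has
positive trace on every hyperplane, and $|X|\le C(n)\tr X$.
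\end{lemma}

\begin{proof}
Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues. Averaging over
permutations of the first $n-1$ of them gives $(s,\dots,s,\lambda_n)\in\Gamma$.
If $s\le0$ then $(0,\dots,0,\lambda_n)\in\Gamma$, which is impossible. So
$\lambda_1+\dots+\lambda_{n-1}>0$. This is the first claim. It also says that
$\lambda_n<\tr X$, which gives the second because $\tr X>0$.
\end{proof}

As in \cite{GV,LN,DN1}, we regularize $f$ by
\[
f^t(\lambda)=f(\lambda+t\sigma_1(\lambda)\one),\qquad t>0 .
\]
This function satisfies \eqref{structure} on a cone of type 2, except that
$f^t(\one)=1+nt$. As $t\downarrow0$, it decreases to $f$ locally uniformly on
$\R^n$.

If $\lambda=\lambda(-g^{-1}A_g)$, then
$\lambda(g^{-1}A_g^{\tau,\alpha})=T\lambda$, where
\[
T\lambda=\alpha\Big(\frac{\tau-1}{n-2}\sigma_1(\lambda)\one-\lambda\Big).
\]
Thus \eqref{modified} is \eqref{main} for the pair $(f\circ T,T^{-1}\Gamma)$.
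Writing $e_n=(0,\dots,0,1)$, we have
\begin{equation}\label{T}
\begin{aligned}
(n-2)Te_n&=\alpha(\tau-1,\dots,\tau-1,\tau+1-n),\\
T(1,\dots,1,-1)&=\alpha(\tau-2,\dots,\tau-2,\tau).
\end{aligned}
\end{equation}
Suppose that $\alpha(n\tau+2-2n)>0$ and $Te_n\in\Gamma$, as is the case in
\cite{Y21}. Then the new pair satisfies \eqref{structure} up to normalization,
and its cone is of type 2.

\begin{proof}[Proof of Corollary \ref{cor-tau}]
By \eqref{T}, the stated range is the set where $Te_n\in\bar\Gamma_k$, and its
endpoints are where $Te_n\in\partial\Gamma_k$. We have
$\alpha(n\tau+2-2n)>0$ throughout. The second line of \eqref{T} shows when
$\mu_{T^{-1}\Gamma_k}\ge1$.

It remains to check that $f\circ T$ has positive partial derivatives at the
endpoints. Let $\xi=Te_n$, and suppose that $Df(\lambda)\cdot\xi=0$ for some
$\lambda\in\Gamma_k$. The function $s\mapsto f(\lambda+s\xi)$ is concave and
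nondecreasing for $s\ge0$, so it is constant there. Hence the polynomial
$\sigma_k(\lambda+s\xi)$ is constant, and the whole line $\lambda+s\xi$ lies
in $\Gamma_k$. Then $\pm\xi\in\bar\Gamma_k$, contrary to Lemma
\ref{lem-type1}.
\end{proof}

\subsection{Two known results}

\begin{theorem}\label{thm-known}
Let $\Gamma$ be of type 2, let $\bar\Omega$ be a compact manifold with smooth
nonempty boundary, and let $0<\psi\in C^\infty(\bar\Omega)$.
\begin{enumerate}
\item[(a)] If \eqref{eq} has a continuous subsolution on $\bar\Omega$, then
$\Omega$ carries a smooth admissible conformal metric.
\item[(b)] If $\bar\Omega$ carries a $C^2$ admissible conformal metric, then
\eqref{eq} has a smooth solution in $\Omega$ that tends to $+\infty$ at
$\partial\Omega$.
\item[(c)] Smooth solutions satisfy interior estimates of all orders in terms
of local $C^0$ bounds.
\end{enumerate}
\end{theorem}

Part (a) is contained in \cite[Theorem 1.7]{DN2}. Part (b) is
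\cite[Theorem 3.9]{Y21}; the boundary behavior is established in its proof.
Part (c) is \cite[Theorem 3.1]{Y21} combined with the Evans--Krylov and
Schauder estimates. The results of \cite{Y21} apply because the case
$\alpha=-1$, $\tau<1$ there is \eqref{main} for $f^t$ with
$t=(1-\tau)/(n-2)$, and every function on a cone of type 2 has the form
$\hat f^{\,t}$ for small $t$. See also \cite{Y23}.

\begin{theorem}[Savin \cite{Savin}]\label{thm-savin}
Let $G(X,p,z,x)$, $x\in B_1$, be continuous and nondecreasing in $X$, with
$G(0,0,0,x)=0$. Suppose that on $\{|X|+|p|+|z|\le c\}$ it is uniformly
elliptic and has bounded $C^2$ norm. For each $\eta>0$ there is
$\varepsilon>0$, depending only on $\eta$, $n$, $c$ and these bounds, such
that every viscosity solution of $G(D^2w,Dw,w,x)=0$ with $|w|\le\varepsilon$
in $B_1$ satisfies $\|w\|_{C^{2,1/2}(B_{1/2})}\le\eta$.
\end{theorem}

We also use the standard fact that $C^2$ solutions of \eqref{eq} are smooth.

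\section{Local gradient estimate and Harnack inequality}\label{sec-local}

Chu, Li and Li \cite{CLL} proved local gradient estimates under two-sided
$C^0$ bounds, and showed that a one-sided bound is not enough when
$\mu_\Gamma=1$. The following estimate holds for every cone.

\begin{theorem}\label{thm-grad}
Let $f$ satisfy \eqref{structure}, allowing $f(\one)\ge1$. Let $g$ be a metric
on the unit ball of $\R^n$ with $\|g\|_{C^3}+\|g^{-1}\|_{C^0}\le\Lambda$. Let
$u\in C^3(\bar B_r)$ solve \eqref{eq} on a coordinate ball $B_r=B_r(y)$ inside
the unit ball, with $e^{2u}(\psi+|\nabla\psi|)\le\Lambda$. Put
$h=\sup_{B_r}u-u+r^2$. Then
\begin{equation}\label{harnack}
|\nabla u|\le \frac Cr\,h\ \text{ in }B_{r/2},\qquad
\sup_{B_{r/2}}h\le C\inf_{B_{r/2}}h,
\end{equation}
where $C$ depends only on $n$ and $\Lambda$.
\end{theorem}

\begin{proof}
The second inequality follows from the first. Let $\eta=1-|x-y|^2/r^2$, and
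let $H$ be the maximum of $r\eta|\nabla u|/h$ over $\bar B_r$. We assume that
$H$ is large and derive a contradiction. All computations are made at a
maximum point, in an orthonormal frame with $e_1=\nabla u/|\nabla u|$. Put
\[
p=|\nabla u|,\qquad z=p/h,\qquad U=\nabla^2u/p .
\]
Since $z\ge H/r$ and $h\ge r^2$,
\[
\frac1{r\eta}=\frac zH,\qquad 1\le\frac zH,\qquad
\frac1p\le\frac z{H^2},\qquad\frac1h\le\frac{z^2}{H^2}.
\]

Let $a=DF/\tr DF$, evaluated at $W=W[u]$. This matrix is positive definite,
has trace one, and commutes with $W$. Concavity and homogeneity give
$\tr DF\ge1$ and $\tr(aW)=\psi e^{2u}/\tr DF=O(1)$. Set
\begin{gather*}
b=p(e_1-2ae_1),\qquad L=a^{ij}\nabla_{ij}+b^i\nabla_i,\qquad
\beta=p(\tfrac12-a_{11}),\\
Q_1=a(Ue_1,Ue_1),\qquad Q'=\sum_{k\ge2}a(Ue_k,Ue_k).
\end{gather*}
The first-order condition at the maximum gives
\begin{equation}\label{first}
Ue_1=-ze_1+O(z/H),\qquad Q_1=a_{11}z^2+O(z^2/H).
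\end{equation}
From $\tr(aW)=O(1)$ we get $\tr(aU)=-\beta+O(1/p)$ and $Lu=p\beta+O(1)$.
Differentiating \eqref{eq} in the direction $e_1$ and commuting derivatives
gives the first of the following estimates; the other two are direct.
\begin{align*}
L\log p&\ge Q'-Q_1-C(1+1/p),\\
L(-\log h)&=z\beta+a_{11}z^2+O(1/h),\\
L\log\eta&\ge-Cz^2/H^2-C|b|z/H .
\end{align*}
The sum of the left sides is nonpositive. Hence, by \eqref{first},
\begin{equation}\label{second}
Q'+z\beta\le Cz(z+|b|)/H .
\end{equation}

We next bound $b$. Write $\tr(aU)=\sum_ka(e_k,Ue_k)$, and apply \eqref{first}
to the term $k=1$ and the Cauchy--Schwarz inequality to the rest. This gives
\begin{equation}\label{trace}
|a_{11}z-\beta|\le\sqrt{(1-a_{11})Q'}+Cz/H ,
\end{equation}
which bounds $b_1=2\beta$ by $C(\sqrt{Q'}+z)$. For $k\ge2$ we have
$b_k=-2pa_{1k}$. The identity $[a,W]=0$ reads
\[
p\,[a,e_1\otimes e_1]=[a,U]+[a,S]/p ,
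\]
and $|aU|^2\le Q_1+Q'$ because $a^2\le a$. Therefore
$|b|\le C(\sqrt{Q'}+z)$, and \eqref{second} becomes
\[
Q'+z\beta\le C(Q'+z^2)/H .
\]
It remains to prove that $Q'+z\beta\ge c(n)(Q'+z^2)$ when $H$ is large.

\emph{Case 1: $a_{11}>1/2$.} Then $\beta<0$, and \eqref{trace} gives
\[
Q'\ge2(|\beta|+z/4)^2\ge\max\{2z|\beta|,\ z^2/8\}.
\]
So $Q'+z\beta\ge Q'/2\ge c(Q'+z^2)$.

In the other two cases $\beta\ge0$, so it is enough to prove
$Q'+z\beta\ge cz^2$.

\emph{Case 2: $1/(8n)\le a_{11}\le1/2$.} By \eqref{trace},
$\beta+\sqrt{Q'}\ge z/(16n)$, and the claim follows.

\emph{Case 3: $a_{11}<1/(8n)$.} Let $\xi$ be a common unit eigenvector of $a$
and $W$ for the least eigenvalue of $W$. Since $f$ is concave and symmetric,
$a\ge\frac1n\xi\otimes\xi$. The inequality $W(\xi,\xi)\le W(e_1,e_1)$ gives
\[
U(\xi,\xi)\le U(e_1,e_1)+O(1/p)\le-z/2 .
\]
Hence $Q_1+Q'\ge\frac1n|U\xi|^2\ge z^2/(4n)$. By \eqref{first},
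$Q'\ge z^2/(16n)$.
\end{proof}

\section{Proof of the existence theorem}\label{sec-exist}

A complete solution satisfies (A) and (B). Conversely, assume (A) and (B), and
let $w_0$ be a subsolution of \eqref{eq} on $M$.

\subsection{The maximal solution}
We combine the exhaustion of \cite{Y22} with the regularization of
\S\ref{sec-cones}. Let $\Omega_j\Subset\Omega_{j+1}$ be smooth connected
domains exhausting $M$. Put $f^{(j)}=f$ if $\Gamma$ is of type 2, and
$f^{(j)}=f^{1/j}$ otherwise.

Since $f^{(j)}\ge f$, the function $w_0$ is a subsolution for $f^{(j)}$. Apply
Theorem \ref{thm-known}(a) on $\Omega_{j+1}$ and then Theorem
\ref{thm-known}(b) on $\Omega_j$. This gives a smooth solution $u_j$ of the
equation for $f^{(j)}$ on $\Omega_j$, tending to $+\infty$ at the boundary. By
comparison,
\[
w\le u_{j+1}\le u_j\quad\text{in }\Omega_j
\]
for every subsolution $w$ of \eqref{eq} on $M$. So the $u_j$ are locally
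uniformly bounded, and by Theorem \ref{thm-grad} they are locally uniformly
Lipschitz. Their limit $u$ is locally Lipschitz and satisfies (i). It solves
\eqref{eq} by the stability of viscosity solutions. If $\Gamma$ is of type 2,
then $u$ is smooth by Theorem \ref{thm-known}(c).

Choose $C$ so large that $\underline u-C$ is a subsolution outside $K_0$ and
$\underline u-C<u$ on $K_0$. Then $\max\{u,\underline u-C\}$ is a subsolution
on $M$. By (i), $u\ge\underline u-C$, so $e^{2u}g$ is complete.

\subsection{Partial regularity}
Let $\Gamma$ be of type 1. As in \cite{Wu}, we prove that $u$ is twice
differentiable almost everywhere and then apply Savin's theorem. The idea of
deducing twice differentiability from a gradient estimate appears in \cite{SY}
for the $\sigma_2$ equation.

Lemma \ref{lem-type1}, applied to $W[u_j]+j^{-1}(\tr W[u_j])g$, gives
$|W[u_j]|\le C\tr W[u_j]$. Hence, locally and uniformly in $j$,
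\[
\Delta u_j\ge-C,\qquad|\nabla^2u_j|\le C(\Delta u_j+C).
\]
Integrating against a cutoff function shows that $\nabla^2u_j$ is bounded in
$L^1_{loc}$, so $\nabla u\in BV_{loc}$. Functions of bounded variation are
differentiable almost everywhere in the $L^1$ sense \cite[Section 6.1]{EG}.
Thus, for almost every $x_0$, there is a quadratic polynomial $P$ in normal
coordinates at $x_0$ such that $v=u-P$ satisfies $v(0)=0$ and
$r^{-n}\int_{B_r}|Dv|=o(r)$. By the Poincar\'e inequality, the means of $v$
over $B_r$ and $B_{r/2}$ differ by $o(r^2)$. Summing over dyadic scales and
using the Poincar\'e inequality again, we obtain
\begin{equation}\label{L1}
r^{-n}\int_{B_r}|v|=o(r^2).
\end{equation}

Let $x$ be near $0$, let $s$ be small, and put $m=\sup_{B_s(x)}v$. The local
maximum principle \cite[Theorem 9.20]{GT} for $u_j-P$ gives, in the limit,
\[
m\le Cs^{-n}\int_{B_{2s}(x)}|v|+Cs^2 .
\]
Next, $u_j-P$ solves the equation for $f^{(j)}$ with background metric
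$e^{2P}g$. So \eqref{harnack} applies to it, and in the limit to $v$.
Therefore $m-v(x)$ is at most a constant times the mean of $m-v+s^2$ over
$B_{s/2}(x)$. The two bounds together give
\[
|v(x)|\le Cs^{-n}\int_{B_{2s}(x)}|v|+Cs^2 .
\]
Take $|x|\le r$ and $s=\theta r$ with $0<\theta<1$. By \eqref{L1},
$\limsup_{r\to0}r^{-2}\sup_{B_r}|v|\le C\theta^2$. Since $\theta$ is
arbitrary, $u=P+o(|x|^2)$. It follows that $F(W[P])=\psi e^{2P}>0$ at $x_0$.
In particular $P$ is admissible there.

The functions $v_r(y)=r^{-2}v(ry)$ tend to zero uniformly on $B_1$. They solve
the rescaled equations $G_r(D^2v_r,Dv_r,v_r,y)=0$. Near the zero jet, $G_r$
depends smoothly on its arguments and on $r$, including at $r=0$, where
\[
G_0(X)=F(W[P](x_0)+X)-F(W[P](x_0)).
\]
This operator is uniformly elliptic near $X=0$. By the implicit function
theorem, for small $r$ there are solutions $\phi_r$ of $G_r=0$ with zero
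boundary values and $\phi_r\to0$ in $C^{4,1/2}(\bar B_1)$. Theorem
\ref{thm-savin} applies to $v_r-\phi_r$, with constants independent of $r$.
Hence $u$ is $C^2$, and so smooth, near $x_0$. The open set on which $u$ is
smooth therefore has full measure. This proves Theorem \ref{thm-main}. \qed

\section{The hypothesis on the compact part}\label{sec-interior}

\subsection{Proof of Theorem \ref{thm-interior}(i)}
We use Yuan's Morse function construction \cite{Y22,Y24}, in the sharper form
of \cite{DN2}, and join it to $h$ by taking a maximum.

Take $\underline g$ as the background metric. Let $K$ be a nonempty compact
set outside which $F(S)\ge\Lambda_0\psi$ and \eqref{nonpar} hold. Since
$\mu_\Gamma\ge1$, the tensor $g-2\nu\otimes\nu$ has eigenvalues in
$\bar\Gamma$ for every unit covector $\nu$. So, by \eqref{mono},
\begin{equation}\label{outer}
F(W[c+Nh])\ge F(S)\ge\Lambda_0\psi\quad\text{in }M\setminus K
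\end{equation}
for all $c\in\R$ and $N\ge0$.

Normalize $h$ so that $\max_Kh=0$. As $h$ does not attain its supremum, there
is an open ball $D$ with $h>0$ on $\bar D$. Let $\Omega\Subset M$ be a smooth
connected domain containing $K\cup\bar D$. Choose a Morse function $v$ on
$\bar\Omega$ that is positive in $\Omega$, with $v=0$ and $dv\ne0$ on
$\partial\Omega$. After composing with a compactly supported diffeomorphism of
$\Omega$, we may assume that all its critical points lie in $D$.

For $w_1=e^{Nv}\ge1$ and $\nu=dv/|dv|$ we have
\[
W[w_1]=S+Nw_1\nabla^2v
+\tfrac12N^2w_1|dv|^2\big(g+(w_1-1)(g-2\nu\otimes\nu)\big).
\]
Fix $N$ large. On $\bar\Omega\setminus D$, this is the sum of a positive
definite tensor and a tensor with eigenvalues in $\bar\Gamma$. So
$F(W[w_1])\ge c\psi$ there, for some $c>0$.

Choose $c_0$ with $1<c_0<\min_Kw_1$. Then choose $N'$ so that $c_0+N'h>w_1$ on
$\bar D$. Define
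\[
w=\begin{cases}
\max\{w_1,\ c_0,\ c_0+N'h\}&\text{in }\Omega,\\
\max\{c_0,\ c_0+N'h\}&\text{in }M\setminus\Omega .
\end{cases}
\]
This function is bounded above. It is continuous because $w_1<c_0$ near
$\partial\Omega$. The maximum is realized by $w_1$ only outside $\bar D$, and
by the other two functions only outside $K$. By \eqref{outer}, $w$ satisfies
(B) with $\Lambda_1=\min\{c,\Lambda_0\}e^{-2\sup w}$. \qed

\subsection{Proof of Theorem \ref{thm-interior}(ii)}
We construct a metric on $\bar B_{R+1}\subset\R^n$ and a function
$\bar u\in C^\infty(B_R)$ such that
\begin{equation}\label{cert}
\bar u\to+\infty\ \text{ at }\partial B_R,\qquad
\lambda(W[\bar u])\notin\bar\Gamma\ \text{ everywhere in }B_R .
\end{equation}
This is enough. If $w$ were a subsolution on $B_{R+1}$, then $w-\bar u$ would
attain a maximum in $B_R$, and $\bar u$ would be admissible at that point.

Let $m(r)>\mu_\Gamma$ be a smooth function on $[1,\infty)$, equal to $n$ on
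$[1,2]$ and to a constant $m_0\in(\mu_\Gamma,1)$ on $[3,\infty)$. Solve
\[
y'=\frac{m}{r}\,y+\frac{m-1}2,\qquad y(1)=1 .
\]
Then $y>0$ on $[1,2]$. For $r\ge3$ we have
$(r^{-m_0}y)'=-\frac12(1-m_0)r^{-m_0}$, and the integral of the right side
diverges. Hence $y$ has a first zero $R>2$.

Let $\bar u$ be smooth on $B_R$, and radial with $\bar u'=1/y$ for
$1\le r<R$. Since $y\le C(R-r)$, it tends to $+\infty$ at $\partial B_R$. Let
$W_0$ denote $W[\bar u]$ for the Euclidean metric. For $r\ge1$, its
eigenvalues are
\[
\Big(\bar u''-\frac{\bar u'^2}2,\ \frac{\bar u'}r+\frac{\bar u'^2}2,\dots\Big)
=\Big(\frac{\bar u'}r+\frac{\bar u'^2}2\Big)(-m,1,\dots,1)\notin\bar\Gamma .
\]
Moreover $\tr W_0<0$ for $1\le r\le2$.

To obtain \eqref{cert} in $B_1$ as well, we add a high-frequency trace-free
wave to the metric. Put
\[
E(\theta)=\cos\theta\,(dx_2^2-dx_3^2)
+\sin\theta\,(dx_2\otimes dx_3+dx_3\otimes dx_2).
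\]
Its eigenvalues are $(1,-1,0,\dots,0)$. This vector is not in $\bar\Gamma$,
since otherwise symmetry and convexity would put all of $\{\sigma_1=0\}$ in
$\bar\Gamma$, giving $\mu_\Gamma=n-1$. By compactness we can fix $\ell$ so
large that $\lambda(W_0-\ell E(\theta))\notin\bar\Gamma$ on $\bar B_1$ for all
$\theta$. Take $\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $\bar B_1$, and set
\[
g_N=|dx|^2+k_N,\qquad k_N=2(n-2)\ell N^{-2}\chi\,E(Nx_1).
\]
As $N\to\infty$ we have $k_N=O(N^{-2})$, $Dk_N=O(N^{-1})$, $D^2k_N=O(1)$, and
\[
2(Ric_{g_N})_{ij}=\partial_l\partial_i(k_N)_{jl}+\partial_l\partial_j(k_N)_{il}
-\Delta(k_N)_{ij}-\partial_i\partial_j\tr k_N+O(N^{-2}).
\]
The tensor $E$ is trace-free and $E(\partial_1,\cdot)=0$. So only the
Laplacian contributes at leading order, and
$A_{g_N}=\ell\chi E(Nx_1)+O(1/N)$. For the metric $g_N$, therefore,
\[
W[\bar u]=W_0-\ell\chi E(Nx_1)+O(1/N)\quad\text{on }\bar B_2 .
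\]
Let $N$ be large. On $\bar B_1$ the eigenvalues lie outside $\bar\Gamma$ by
the choice of $\ell$. On $\bar B_2\setminus B_1$ the trace is negative.
Outside $B_2$ the metric is Euclidean. This proves \eqref{cert}. Finally,
$e^{2u_{B_{R+1}}}g_N$ is complete on $B_{R+1}$ and hyperbolic outside
$B_2$. \qed

\subsection{Proof of Corollary \ref{cor-ricci}}
Let $r$ be the distance from the center of the ball in the Cartan--Hadamard
manifold. Choose a negative $h\in C^2(M)$ equal to $-e^{-\sqrt\delta\,r}$ near
infinity. By Hessian comparison,
\[
\nabla^2h\ge\delta e^{-\sqrt\delta\,r}(g-2\,dr\otimes dr)
\]
near infinity. So \eqref{nonpar} holds whenever $\mu_\Gamma\ge1$. In both
parts of the corollary, (A) holds with $\underline u=0$. For the Ricci tensor,
$(\tau,\alpha)=(0,-1)$, and \eqref{T} shows that the cone $T^{-1}\Gamma_k$ is
of type 2 with $\mu\ge1$. Both parts now follow from Theorems \ref{thm-main}
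and \ref{thm-interior}. \qed

\begin{remark}\label{rem-cusp}
Condition (A) alone is not sufficient for any cone. Let $M$ be the product of
a flat torus $T^{n-2}$ and a nonnegatively curved plane with a flat
cylindrical end. The end of $M$ is $T^{n-1}\times(1,\infty)$. On it
$t^{-2}g$ is a hyperbolic cusp, so (A) holds with $\psi=1/2$. Comparison with
$u_B$ in the universal cover of the end shows that any subsolution is at most
$\log(2/(t-1))$ there. So a subsolution attains its maximum on $M$. At that
point $F(-A_g)>0$, which contradicts $R_g\ge0$.
\end{remark}

\section{Nonexistence of smooth solutions}\label{sec-nonsmooth}

In this section $\psi\equiv1/2$. We deform a conformal class only in a region
where all solutions are nearly hyperbolic. If every admissible class had a
smooth solution, smoothness would persist along the deformation. We end the
deformation at a class where symmetry rules out smooth solutions.

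\subsection{Uniqueness of complete solutions}

\begin{lemma}\label{lem-unique}
Let $(M,g)$ be complete and isometric, outside a compact set $K$, to the
complement of a ball in $\mathbb H^n$. If $e^{2v}g$ is a complete $C^2$
solution, then $v\to0$ at infinity. In particular there is at most one such
solution.
\end{lemma}

\begin{proof}
Let $R<\dist(x,K)$. Comparison with the complete hyperbolic metric of the
geodesic ball $B_R(x)$ gives $v(x)\le\log\coth(R/2)$. Hence $\limsup v\le0$ at
infinity, and $v\le C_1-1$ on $M$ for some $C_1\ge1$. By Theorem
\ref{thm-grad},
\begin{equation}\label{loggrad}
|\nabla\log(C_1-v)|\le C\quad\text{where }\dist(\cdot,K)\ge1 .
\end{equation}

Suppose that $\liminf v<-\varepsilon<0$ at infinity. Let
$\zeta=\zeta_0(\dist(x,\cdot)/R)$, where $\zeta_0:[0,1]\to[0,1]$ is smooth,
vanishes near $0$, and has $\zeta_0(1)=1$. Fix $R$ so large that
$F(W[-\zeta])>\frac12e^{-2\varepsilon}$ on hyperbolic balls $B_R(x)$.

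Let $K'=\{\dist(\cdot,K)\le R+1\}$, and let $x\notin K'$ satisfy
$v(x)\le-\varepsilon$. If $v+\zeta$ attained its minimum over $\bar B_R(x)$ at
an interior point, we would have $v\le-\varepsilon$ and
$\frac12e^{2v}\ge F(W[-\zeta])$ there, which is impossible. So there is
$x'\in\partial B_R(x)$ with $v(x')\le v(x)-1$.

Choose an integer $m\ge1$ with $v\ge-m$ on $K'$, and a point $x_0$ with
$v(x_0)\le-\varepsilon$ and $\dist(x_0,K')>mR$. Iterating the previous step
gives points $x_j$ with $\dist(x_j,x_{j+1})=R$ and $v(x_j)<-j$. The iteration
never enters $K'$: for $j\le m$ this follows from the distance bound, and for
$j>m$ from $v(x_j)<-m$.

By \eqref{loggrad}, $C_1-v\ge e^{-CR}j$ on the geodesic segment from $x_j$ to
$x_{j+1}$. So the union of these segments has finite length in $e^{2v}g$. It
leaves every compact set because $v(x_j)\to-\infty$. This contradicts
completeness. Hence $v\to0$, and uniqueness follows by comparison.
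\end{proof}

\subsection{A family of conformal classes}
Let $\omega:S^{n-1}\to(0,2]$ be smooth and even in $x_n$. Require that
$\omega=1/20$ within $40^\circ$ of the poles $\pm e_n$, and $\omega=2$ within
$40^\circ$ of the equator. For $s\in[0,1]$ put
\[
\Omega_s=\{r\theta:\ \theta\in S^{n-1},\ 0\le r<1-s+s\,\omega(\theta)\},
\qquad d_s=\dist(\cdot,\partial\Omega_s).
\]
Thus $\Omega_0$ is the unit ball, and $\Omega_1$ is pinched at the origin.

Fix $\delta_0$ so small that every $\Omega_s$ satisfies the interior and
exterior ball conditions with radius $2\delta_0$. Using normal coordinates and
the radial projection of $\partial\Omega_s$, identify the collar
$\{0<d_s\le\delta_0\}\subset\Omega_s$ with $(0,\delta_0]\times S^{n-1}$. Then
$|dx|^2=dt^2+\gamma_{s,t}$ with $t=d_s$, where $\gamma_{s,t}$ is smooth in
$(s,t)\in[0,1]\times[0,\delta_0]$.

For small $\kappa>0$, choose a smooth function $0\le\zeta(t)\le1$ with
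$\zeta=0$ for $t\le\kappa^2$, $\zeta=1$ for $t\ge\kappa$, and
$|t\zeta'|+|t^2\zeta''|\le C/|\log\kappa|$. On the collar define
\[
\hat g_s=(t-t^2/2)^{-2}\big(dt^2+\zeta\gamma_{s,t}+(1-\zeta)\gamma_{0,t}\big).
\]
Its sectional curvatures are $-1+O(t+1/|\log\kappa|)$. After shrinking
$\delta_0$, we therefore have
\begin{equation}\label{quarter}
-A_{\hat g_s}\ge\tfrac14\hat g_s
\end{equation}
for all $s$ and all small $\kappa$. For $t\ge\kappa$ we have
$\hat g_s=e^{2\ell_s}|dx|^2$, where $\ell_s=-\log(d_s-d_s^2/2)$. For
$t\le\kappa^2$, $\hat g_s$ is exactly the Poincar\'e metric on
$\{1-\kappa^2\le|x|<1\}$.

For part (i) of Theorem \ref{thm-nonsmooth}, let $Y=\mathbb H^n$. For part
(ii), let $Y$ be a closed hyperbolic manifold into which the Poincar\'e ball
$\{|x|\le1-\kappa^2/2\}$ embeds isometrically, in such a way that
$x_n\mapsto-x_n$ extends to an isometry of $Y$. Such manifolds exist for every
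$\kappa$. Indeed, the integral orthogonal group of
$x_1^2+\dots+x_n^2-\sqrt2\,x_{n+1}^2$ over $\mathbb Z[\sqrt2]$ gives a
cocompact lattice that contains this reflection \cite{Borel}. By residual
finiteness, it has torsion-free normal subgroups of finite index whose
quotients have arbitrarily large injectivity radius.

Remove $\{|x|\le1-\kappa^2\}$ from $Y$, and insert
$\{d_s\ge\kappa^2\}\subset\Omega_s$ in its place. We obtain a manifold $M_s$
diffeomorphic to $Y$, with a conformal class described as follows.
\begin{itemize}
\item On the \emph{core} $\{d_s\ge\kappa\}$, it is the Euclidean class.
\item On the \emph{outer part} $M_s\setminus\{d_s>\delta_0\}$, it is the class
of $\hat g_s$, extended by the metric of $Y$.
\end{itemize}
The reflection acts conformally on $M_s$, and $M_0=Y$.

\subsection{Estimates on the core}
Suppose that $M_s$ carries a complete $C^2$ solution in this class, and write
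it as $e^{2u}|dx|^2$ on the core.

\begin{lemma}\label{lem-balls}
There is $C_0$, independent of $s$ and of small $\kappa$, such that for every
Euclidean ball $B$:
\begin{enumerate}
\item[(a)] $u\le u_B$ in $B$, if $B$ lies in the core;
\item[(b)] $u\ge u_B$ on the core, if $\dist(B,\Omega_s)\ge e^{C_0}\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the comparison principle. For (b), choose $C_0\ge1$ such that
$\ell_s-C_0<u_{B_3(0)}$ on $\{d_s=\delta_0\}$. For small $\kappa$ the reverse
inequality holds on $\{d_s=\kappa\}$. By \eqref{quarter},
$e^{-2C_0}\hat g_s$ is a subsolution on the outer part. The hyperbolic metric
of $B_3(0)$ is a solution on the core. Taking the larger of these two metrics
on the overlap gives a continuous subsolution on $M_s$.

Our solution lies above this subsolution by comparison; when $Y=\mathbb H^n$
we use Lemma \ref{lem-unique} at infinity. Hence, on $\{d_s=\kappa\}$,
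\[
u\ge-\log\kappa-C_0\ge-\log\dist(B,\Omega_s)\ge u_B .
\]
Comparison on the core now gives (b).
\end{proof}

Let $\delta$ be small and $e^{C_0}\kappa\le\delta^2$. Given $x$ with
$\delta/4\le d_s(x)\le4\delta$, take the interior and exterior balls of radius
$\delta_0$ tangent to $\partial\Omega_s$ at the point nearest to $x$. Move
each of them a distance $\delta^2$ away from $\partial\Omega_s$ along the
normal. Lemma \ref{lem-balls} for these balls gives
$|u(x)-\ell_s(x)|\le C\delta$.

Now let $\delta/2\le d_s(x)\le3\delta$. For $|y|\le1/4$, the function
$u(x+\delta y)+\log\delta$ is a solution. It lies within $C\delta$ of the
half-space solution
\[
-\log\big(d_s(x)/\delta+Dd_s(x)\cdot y\big).
\]
The function $\ell_s(x+\delta y)+\log\delta$ lies within $C\delta$ of the same
solution in $C^2$. These half-space solutions form a compact family, so
Theorem \ref{thm-savin} gives
\begin{equation}\label{collar}
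\sum_{i=0}^2\delta^i|D^i(u-\ell_s)|\le\varepsilon(\delta)
\quad\text{on }\{\delta/2\le d_s\le3\delta\}.
\end{equation}
Here $\varepsilon(\delta)\to0$ as $\delta\to0$, and $\varepsilon(\delta)$ does
not depend on $s$, $\kappa$, $Y$ or the solution. This use of Savin's theorem
near the boundary follows \cite{LNX}.

\subsection{Proof of Theorem \ref{thm-nonsmooth}}
We choose $\delta$ small, then $\kappa$ small, and then $Y$. Call $s$
\emph{good} if the conformal class of $M_s$ contains a smooth admissible
metric that equals $\hat g_s$ outside $\{d_s>\delta\}$. Clearly $s=0$ is good.
If some good $M_s$ has no complete $C^2$ solution, the theorem is proved. So
suppose that every good $M_s$ has one.

\emph{Step 1: every $s$ is good.} Let $s$ be good, and let $u$ be the
corresponding solution on the core. Let $\chi$ be a fixed cutoff function with
$\chi=0$ near $(-\infty,1]$ and $\chi=1$ near $[2,\infty)$. For $s'$ close to
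$s$, define on $\{d_{s'}\ge\delta\}\subset\Omega_{s'}$
\[
u'=\chi(d_{s'}/\delta)\,u+\big(1-\chi(d_{s'}/\delta)\big)\ell_{s'} .
\]
There is $\theta>0$, depending only on $\delta$ and the family of domains,
such that the following hold when $|s'-s|\le\theta$:
\begin{itemize}
\item $\{d_{s'}\ge\delta\}\subset\{d_s\ge\delta/2\}$, so $u'$ is well defined;
\item $\{\delta\le d_{s'}\le2\delta\}\subset\{\delta/2\le d_s\le3\delta\}$;
\item $\sum_{i\le2}\delta^i|D^i(\ell_s-\ell_{s'})|\le\delta$ on
$\{\delta\le d_{s'}\le2\delta\}$.
\end{itemize}
On this last set, \eqref{collar} shows that the $C^2$ norm of $u'-\ell_{s'}$
with respect to $\hat g_{s'}$ is at most $C(\varepsilon(\delta)+\delta)$. If
$\delta$ was chosen small, then $u'$ is admissible there by \eqref{quarter}.
Where $d_{s'}\ge2\delta$ we have $u'=u$, which is smooth and admissible. So
$e^{2u'}|dx|^2$, extended by $\hat g_{s'}$, shows that $s'$ is good. Since
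$\theta$ does not depend on $s$, finitely many steps reach $s=1$.

\emph{Step 2: $M_1$ has no complete $C^2$ solution.} Such a solution is
unique, by comparison when $Y$ is closed and by Lemma \ref{lem-unique} when
$Y=\mathbb H^n$. Hence $u$ is even in $x_n$.

The closed ball $\bar B_{1/10}(e_n/5)$ lies within $30^\circ$ of $e_n$ and in
$\{|x|\ge1/10\}$, so it is disjoint from $\bar\Omega_1$. The disc
$\Sigma=\{x_n=0,\ |x|\le1\}$ lies in $\Omega_1$, as do the closed balls
$\bar B_{1/2}(y)$ for $y\in\partial\Sigma$. For small $\kappa$, Lemma
\ref{lem-balls} gives
\[
u(0)\ge\log\frac{20}3>\log4\ge\max_{\partial\Sigma}u .
\]
So $u|_\Sigma$ has an interior maximum. At that point $Du=0$, because $u$ is
even in $x_n$. Hence $W[u]=D^2u$ there, and this tensor is nonpositive on the
hyperplane $\{x_n=0\}$. This contradicts Lemma \ref{lem-type1}.

Steps 1 and 2 contradict the assumption that every good $M_s$ has a complete
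$C^2$ solution. The theorem follows. \qed

\end{document}
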